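\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\GV}{\mathfrak V}
\newcommand{\bn}{\mathbf n}
\newcommand{\CD}{\mathcal D}
\newcommand{\CW}{\mathcal W}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CE}{\mathcal E}
\newcommand{\CT}{\mathcal T}
\newcommand{\RS}{\mathrm S}
\newcommand{\RI}{\mathrm I}
\newcommand{\ST}{\mathsf T}
\newcommand{\SR}{\mathsf R}
\newcommand{\rd}{\mathrm d}
\newcommand{\ro}{\mathrm o}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cond}[thm]{Condition}
\theoremstyle{definition}
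\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Widom's formula for interacting fermions]
{Widom's formula for interacting fermions: entanglement entropy at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Entanglement entropy, Widom's formula, Hubbard model, Fermi surface}

\begin{abstract}
We consider lattice fermions with a weak finite-range interaction, such as the Hubbard model, in any dimension $d\ge2$. We prove that the mutual information between a region of size $\alpha$ and its complement obeys the logarithmically enhanced area law with Widom's coefficient, both in the ground state and at a low temperature $T$. As for the free gas, the logarithm is that of $\min\{\alpha,1/T\}$. The coupling constant $g$ need only be bounded by a negative power of this logarithm, so the formula holds up to lengths and inverse temperatures $\exp(|g|^{-\kappa})$. The Fermi surface is assumed regular, with no condition on its curvature. The proof shows that the interacting system and a free gas with a renormalized dispersion have the same mutual information up to a term of the order of the surface area.
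\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the entanglement of fermions that have a Fermi surface and interact with each other. The Hamiltonian is
\begin{equation}\label{H:eq}
H=d\Gamma(h)+gV,
\end{equation}
where $h=h(\xi)$ is a dispersion relation on $\Z^d$, $d\ge 2$, and $V$ is a two-body interaction of finite range. The standard example is the Hubbard model. Let $\rho$ be the equilibrium state at temperature $T\ge0$. For a bounded region $\Lambda\subset\R^d$ let $A=\alpha\Lambda\cap\Z^d$, and let $B$ be the complement of $A$. We study the mutual information
\begin{equation}\label{I:eq}
\RI(\rho)=\RS(\rho_A)+\RS(\rho_B)-\RS(\rho)
\end{equation}
in the thermodynamic limit, as $\alpha\to\infty$ and $T\to0$. Here $\RS$ is the von Neumann entropy. For a pure state, $\RI(\rho)$ is twice the entanglement entropy $\RS(\rho_A)$.

If $g=0$, then \eqref{I:eq} is expressed through traces of functions of truncated Wiener--Hopf (on the lattice, Toeplitz) operators. D.~Gioev--I.~Klich \cite{GK} noticed that a conjecture of H.~Widom \cite{Wid82} predicts the growth $\alpha^{d-1}\log\alpha$ at $T=0$. The conjecture was proved by A.V.~Sobolev \cite{Sob13}, and the formula for the entropy by H.~Leschke--A.V.~Sobolev--W.~Spitzer \cite{LSS}. The passage to positive temperature was described in \cite{Sob17}. For a free gas in $\R^d$ with two spin states the result of that paper reads
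\begin{equation}\label{widom:eq}
\RI(\rho)=\Bigl(\frac{4\pi^2}{3}\,\GV_1+o(1)\Bigr)\,\alpha^{d-1}\log\min\Bigl\{\alpha,\frac1T\Bigr\},
\end{equation}
where $\GV_1$ is the integral \eqref{V1:eq} over $\partial\Lambda$ and the Fermi surface. Later work has treated external potentials \cite{MS,MZ} and rougher regions, see \cite{KL} and the references there. All these results concern non-interacting particles.

The physical interest of \eqref{widom:eq} rests on the belief that it survives the interaction. This was argued by B.~Swingle \cite{Sw} and by W.~Ding--A.~Seidel--K.~Yang \cite{DSY}, and was examined numerically in \cite{MT}. The general estimates for interacting systems, such as the thermal area law $\RI\lesssim\alpha^{d-1}/T$ of \cite{WVHC} or the thermodynamic bounds of \cite{GA}, are far from \eqref{widom:eq}. The constructive renormalization group controls correlation functions for $d=2$, see \cite{DR,FKT,BGM}, and part of the expansion for $d=3$, see \cite{DMR}. It does not give the von Neumann entropy of a subsystem. We know of no published proof of \eqref{widom:eq} for the Hubbard model.

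Our main result, Theorem \ref{main:thm}, establishes \eqref{widom:eq} for the Hamiltonian \eqref{H:eq}, in every dimension $d\ge2$ and for both signs of $g$, under the condition
\begin{equation}\label{range:eq}
\min\{\alpha,1/T\}\le\exp(|g|^{-\kappa}),
\end{equation}
with some $\kappa=\kappa(d)>0$. It includes ground states, and arbitrarily large regions at temperatures $T\ge\exp(-|g|^{-\kappa})$. The range \eqref{range:eq} extends beyond every power of $1/|g|$. Some such restriction is expected to be necessary, see Remark \ref{range:rem}.

The proof has three ingredients. The first is a unitary transformation that brings $H$ to the form $d\Gamma(e)+R$, where $e$ is a renormalized dispersion and $R$ is small relative to the excitation energy. Formal constructions of this kind go back to \cite{GW,Weg}, and were proposed as a realization of Landau's quasi-particles in \cite{HU}. We update the dispersion at each scale, as in \cite{BGM}, and truncate the series at a large order, as in \cite{ADHH}. The usual obstacle for $d\ge2$ is that a propagator supported near a curved Fermi surface has a large $\ell^1$-norm. We avoid this norm, and with it the decomposition into sectors. In Section \ref{graph:sect} we bound the operator norm of a Feynman graph by the norms of its lines as multipliers on $H^{1/2}$. Only $C^1$-control of $e$ is then needed.

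The second ingredient is an estimate for the entanglement created by this transformation. It is a variant of the small incremental entangling theorem \cite{VMV}, in which the $\ell^1$-norm of the generator appears only under a logarithm.

The third ingredient compares the transformed state with a free one. We mix the two states in a layer around $\partial A$, and apply the Gibbs variational principle to the result. This gives Theorem \ref{comp:thm}. Since $e$ is not uniformly smooth, the known asymptotic formulas do not apply to the free gas so obtained, and we prove the version that we need.

The results are stated in Section \ref{main:sect}. Sections \ref{schatten:sect} and \ref{free:sect} deal with the free gas. Section \ref{graph:sect} contains the bounds for graphs, and Section \ref{normal:sect} the normal form. The proof is completed in Section \ref{proof:sect}.

We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$ with a constant that depends only on $d,h,V,\Lambda$ and on fixed exponents. The relation $X\asymp Y$ means two-sided bounds. We put $\langle t\rangle=1+|t|$. The $r$-neighbourhood of a lattice set $X$ is denoted by $X^r$, and its indicator function by $1_X$.

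\section{Preliminaries. Main result}\label{main:sect}

\subsection{The model}
We work on the torus $\Z_K^d=(\Z/K\Z)^d$, whose size $K$ is sent to infinity first. The annihilation operators are $a_\sigma(f)$, $f\in\ell^2(\Z_K^d)$, $\sigma\in\{\uparrow,\downarrow\}$, and $a_{x\sigma}=a_\sigma(\delta_x)$. A function $b$ on $\mathbb T^d=(\R/2\pi\Z)^d$ is identified with the Fourier multiplier with kernel $\check b(x-y)$, and
\[
d\Gamma(b)=\sum_{x,y,\sigma}\check b(x-y)\,a^*_{x\sigma}a_{y\sigma}.
\]
Integrals in $\xi$ denote mean values over the dual lattice, or over $\mathbb T^d$ when we work on $\Z^d$.

\begin{cond}\label{model:cond}
Let $d\ge2$.
\begin{enumerate}
\item The function $h$ is a real trigonometric polynomial with $|h|\le1/2$. The set $\{h=0\}$ is non-empty, and $\nabla h\ne0$ on it.
\item The operator $V$ is the sum of the translates of a fixed finite linear combination of monomials $a^*a^*aa$. It is self-adjoint, conserves the number of particles of each spin, and is invariant under the exchange of the spins.
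\item The set $\Lambda\subset\R^d$ is bounded and open, with Lipschitz boundary.
\end{enumerate}
\end{cond}

The chemical potential is included in $h$, and the bound $|h|\le 1/2$ only fixes the unit of energy. For the Hubbard model $V=\sum_xa^*_{x\uparrow}a^*_{x\downarrow}a_{x\downarrow}a_{x\uparrow}$ and $h$ is a multiple of $\sum_i\cos\xi_i+\mu$, where $|\mu|<d$ and $d-\mu$ is not an even integer.

For $T>0$ we put $\rho=e^{-H/T}/\tr e^{-H/T}$. For $T=0$ we allow any density matrix on the ground state space that commutes with the translations and with the two particle numbers. All estimates are uniform in this choice.

\subsection{The main result}
Let $\Omega=\{h<0\}$, and let $\bn_x$, $\bn_\xi$ be the unit normals to $\partial\Lambda$, $\partial\Omega$. Put
\begin{equation}\label{V1:eq}
\GV_1=\frac1{(2\pi)^{d+1}}\int_{\partial\Lambda}\int_{\partial\Omega}|\bn_x\cdot\bn_\xi|\,dS_\xi\,dS_x.
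\end{equation}
We use throughout the notation
\[
\la=\max\{T,\alpha^{-1}\},\qquad L=\log\frac1\la,\qquad P=\alpha^{d-1},
\]
and assume that $\la$ is small.

\begin{thm}\label{main:thm}
Suppose that Condition \ref{model:cond} holds. There is a number $\kappa>0$, depending only on $d$, such that
\begin{equation}\label{main:eq}
\lim_{\substack{\la\to0\\ |g|\le L^{-1/\kappa}}}\ \limsup_{K\to\infty}\
\biggl|\frac{\RI(\rho)}{\alpha^{d-1}\log\frac1\la}-\frac{4\pi^2}{3}\,\GV_1\biggr|=0.
\end{equation}
If $\alpha T\le1$, and in particular for ground states, the same formula holds with $2\,\RS(\rho_A)$ in place of $\RI(\rho)$.
\end{thm}

The theorem follows at once from the next two. They involve a dispersion $e$ of the following kind. Put $s_0=4d+4$.

\begin{cond}\label{e:cond}
The function $e$ is a real trigonometric polynomial of degree at most $\la^{-2}$. It satisfies $|\nabla^je|\lesssim\la^{1-j}$ for $1\le j\le s_0$, and
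\[
\|e-h\|_{C^1}\le L^{-1},\qquad
\sum_z\bigl(|z|^3+\la|z|^4\bigr)\,|\check e(z)-\check h(z)|^2\le L^{-1}.
\]
\end{cond}

Let $n=(1+\exp(e/\la))^{-1}$ be the Fermi symbol, and let $\rho_0$ be the quasi-free state with one-body density matrix $n$ for each spin. For an operator $b$ on the one-particle space put
\[
b_\rd=1_Ab1_A+1_Bb1_B,\qquad b_\ro=b-b_\rd.
\]
With $\eta(t)=-t\log t-(1-t)\log(1-t)$ we have $\RI(\rho_0)=2\tr[\eta(n_\rd)-\eta(n)]$.

\begin{thm}\label{comp:thm}
Suppose that Condition \ref{model:cond} holds, $|g|\le L^{-1/\kappa}$, and $K$ is sufficiently large depending on $\alpha$. Then there is a function $e$ satisfying Condition \ref{e:cond} such that
\[
\RI(\rho)=\RI(\rho_0)+O(\alpha^{d-1}).
\]
If $\alpha T\le1$, then also $\RI(\rho)=2\,\RS(\rho_A)+O(\alpha^{d-1})$.
\end{thm}

\begin{thm}\label{free:thm}
Let $K\to\infty$ and then $\la\to0$. Uniformly in $\alpha\ge1/\la$ and in $e$ satisfying Condition \ref{e:cond},
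\[
\tr[\eta(n_\rd)-\eta(n)]=\Bigl(\frac{2\pi^2}{3}\GV_1+o(1)\Bigr)PL .
\]
\end{thm}

\begin{rem}\label{range:rem}
We do not treat the limit $\la\to0$ at fixed $g$, and \eqref{main:eq} is not expected to hold there in general. For an attractive interaction one expects a superconducting gap of order $e^{-c/|g|}$, which cuts off the logarithm. Thus \eqref{range:eq} should be optimal apart from the value of $\kappa$, which in our proof is small. The proof does not cover R\'enyi entropies of order different from one.
\end{rem}

\subsection{Some known facts}
We denote by $\|\cdot\|_p$ the Schatten--von Neumann (quasi-)norms, and fix $q=3/4$. Rotfel'd's inequality \cite{Rot} states that $\tr f(|X+Y|)\le\tr f(|X|)+\tr f(|Y|)$ for concave non-decreasing $f$ with $f(0)=0$. In particular, $\|\cdot\|_p^p$ is subadditive for $p\le1$. Taking $f(t)=t-t\log t$ on $[0,1]$, so that $\eta(t)=f(t)+f(1-t)-1$, we also get
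\begin{equation}\label{rot:eq}
|\tr\eta(\gamma)-\tr\eta(\gamma')|\lesssim\|\gamma-\gamma'\|_q^q,\qquad 0\le\gamma,\gamma'\le1.
\end{equation}
The next estimate is a special case of \cite[Theorem 2.10]{Sob14}, in the form given in \cite[Section 2]{Sob17}.

\begin{prop}\label{sob:prop}
Let $f$ be continuous, supported in $[t_0-r,t_0+r]$, and $C^2$ away from $t_0$, with $|f^{(j)}(t)|\le|t-t_0|^{7/8-j}$ for $j\le2$. Then for a bounded self-adjoint $X$ and an orthogonal projection $E$,
\[
\|f(EXE)E-Ef(X)\|_1\lesssim r^{1/8}\|EX(1-E)\|_q^q.
\]
\end{prop}

All states below are even. We use for them the usual properties of entropy: subadditivity, the Araki--Lieb inequality, and monotonicity of relative entropy and mutual information, see e.g. \cite{AM}. If $\om$ has one-body density matrix $\gamma$, then $\tr\eta(\gamma)-\RS(\om)$ is the entropy of $\om$ relative to the quasi-free state with the same $\gamma$. Hence for every set $X$,
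\begin{equation}\label{gauss:eq}
0\le\tr\eta(1_X\gamma1_X)-\RS(\om_X)\le\tr\eta(\gamma)-\RS(\om).
\end{equation}

\section{Estimates for the Fermi symbol}\label{schatten:sect}

Let $\partial A$ be the set of sites that have a neighbour on the other side of the partition. Since $\partial\Lambda$ is Lipschitz,
\begin{equation}\label{layer:eq}
|(\partial A)^r|\lesssim rP(1+r/\alpha)^{d-1},\qquad r\ge1.
\end{equation}
Suppose that $\|e-h\|_{C^1}\le L^{-1}$. A fixed neighbourhood of $\partial\Omega$ is covered by finitely many cubes, in each of which one partial derivative of $e$ is bounded away from zero. Outside this neighbourhood $|e|\gtrsim1$. So the shell $\{|e|\le\mu\}$ is covered by $O(\mu^{1-d})$ cubes of side $\mu$, and it meets a ball of radius $r\ge\mu$ in a set of measure $O(r^{d-1}\mu)$. This also holds on the dual lattice, since we always have $\mu\ge\la^2$ and $K\ge\la^{-3}$.

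Now let $e$ satisfy Condition \ref{e:cond}. Then $|\nabla^jn|\lesssim(\la+|e|)^{-j}$ for $j\le s_0$. Take a Whitney partition of unity $\{\phi_\nu\}$ on $\mathbb T^d$. Each $\phi_\nu\ge 0$ is supported in a ball with centre $\xi_\nu$ and dyadic radius $\tau_\nu$, on which $\la+|e|\asymp\tau_\nu$, and $|\nabla^j\phi_\nu|\lesssim\tau_\nu^{-j}$. There are $O(L)$ values of $\tau_\nu$, and each value $\tau$ occurs $O(\tau^{1-d})$ times. We write $\chi$ for the indicator function of $\{e<0\}$.

\begin{lem}\label{schatten:lem}
\begin{enumerate}
\item We have $\|1_An1_B\|_q^q\lesssim PL$. If $A_0\subset A$ and $B_0\subset B$ are at distance at least $1/\la$, then $\|1_{A_0}n1_{B_0}\|_q^q\lesssim P$.
\item Let $|X^{1/\la}|\lesssim P/\la$. Let $u,v$ be real functions on the lattice with Lipschitz constants $O(\la)$, such that $u^2+v^2=1$ and $u=1$ outside $X$. Then $\|unu+vnv-n\|_q^q\lesssim P$.
\item For the same $X$ we have $\|1_X(n-\chi)\|_q^q\lesssim P$. Moreover, $\|1_Xb1_X\|_q^q\lesssim P$ for every multiplier with $|b|\le1$ and $\int|e||b|\lesssim\la^2$.
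\end{enumerate}
\end{lem}

\begin{proof}
Let $b$ be supported in a ball of radius $\tau$, with $|\nabla^jb|\lesssim\tau^{-j}$ for $j\le s_0$. Partition the lattice into cubes of side $\asymp1/\tau$. For any two of them and any $p>0$,
\begin{equation}\label{block:eq}
\|1_Qb1_{Q'}\|_p\lesssim\langle\tau\dist(Q,Q')\rangle^{-s_0}.
\end{equation}
Indeed, up to a modulation the kernel is $\tau^d$ times a function of $\tau(x-y)$, all of whose derivatives obey this bound. Its Fourier series on a slightly larger product of cubes is a sum of rank one operators with rapidly decreasing norms.

(1) Apply \eqref{block:eq} to $b=\phi_\nu n$, $\tau=\tau_\nu$. By \eqref{layer:eq} there are $O(r^{2d}P\tau^{d-1})$ pairs $Q,Q'$ at distance at most $r/\tau$, $r\ge1$, that meet $A$ and $B$ respectively. So each dyadic $\tau$ contributes $O(P)$. For $A_0,B_0$ only $r\gtrsim\tau/\la$ occurs, and the contribution is $O(P\la/\tau)$.

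(2) The kernel is $-\frac12[(u(x)-u(y))^2+(v(x)-v(y))^2]\,\check n(x-y)$. It vanishes on $Q\times Q'$ unless one of the cubes meets $X$, and $O(\tau^dP/\la)$ cubes do so. Subtract from $u,v$ their values at a point of $Q$ and expand the squares. This shows that each block gains the factor $(\la/\tau)^2\langle\tau\dist(Q,Q')\rangle^2$ over \eqref{block:eq}. So each $\tau$ contributes $O(P(\la/\tau)^{2q-1})$, which is summable.

(3) Let $\Sigma_\mu=\{\mu\le\la+|e|<2\mu\}$, $\mu=2^j\la$. Cover it by $O(\mu^{1-d})$ cubes $\Sigma$ of side $\mu$, and cover $X$ by $O(\mu^dP/\la)$ cubes $Q$ of side $1/\mu$. Majorizing $1_\Sigma$ by a smooth bump and using \eqref{block:eq}, we get $\|1_Q1_\Sigma\|_p^2=\|1_Q1_\Sigma1_Q\|_{p/2}\lesssim1$. Hence $\|1_X1_{\Sigma_\mu}\|_p^p\lesssim P\mu/\la$ for $0<p\le1$. As $|n-\chi|\le\exp(-|e|/\la)$, the first bound follows. For $Y=1_Xb1_{\Sigma_\mu}1_X$ we also have
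\[
\|Y\|_1\le|X|\int_{\Sigma_\mu}|b|\lesssim P\la/\mu .
\]
By H\"older's inequality, $\|Y\|_q^q\le\|Y\|_1^{2/3}(\|Y\|_{1/4}^{1/4})^{1/3}\lesssim P(\la/\mu)^{1/3}$. It remains to sum over $\mu$.
\end{proof}

\section{Asymptotics for the free gas. Proof of Theorem \ref{free:thm}}\label{free:sect}

We begin with polynomials. For fixed $\la$ and $\alpha$ their traces converge to those on $\Z^d$ as $K\to\infty$, uniformly in $e$, so we work on $\Z^d$. Put
\[
\ST(b_1,\dots,b_p)=\tr\bigl[b_1\cdots b_p-(b_1)_\rd\cdots(b_p)_\rd\bigr]
=\sum_{z_1+\dots+z_p=0}G(z)\prod_i\check b_i(z_i).
\]
Here $G(z)$ is the number of $x$ such that the points $x+s_i$, $s_i=z_1+\dots+z_i$, $1\le i\le p$, do not all lie on the same side of the partition. With $r=\max|s_i|$ we have $G\lesssim rP$ and
\begin{equation}\label{geom:eq}
\Bigl|G(z)-P\int_{\partial\Lambda}\bigl(\max_i\bn_x\cdot s_i-\min_i\bn_x\cdot s_i\bigr)dS_x\Bigr|
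\lesssim P\bigl(1+r\,\varpi(r/\alpha)\bigr),
\end{equation}
where $\varpi$ is bounded and $\varpi(t)\to0$ as $t\to0$. To see this, replace the number of lattice points by the volume, at the cost of $O(P)$. In a chart where $\Lambda$ is the epigraph of a Lipschitz function, the set in question meets each vertical line in an interval. Its length is given by differences of this function, and the difference quotients converge in $L^1_{\rm loc}$, uniformly in the direction.

\begin{lem}\label{var:lem}
For $j,k\ge1$ we have $\ST(n^j,n^k)=(2\GV_1+o(1))PL$.
\end{lem}

\begin{proof}
Note that $\ST(b_1,b_2)=\tr(b_1)_\ro(b_2)_\ro$ and $\|b_\ro\|_2^2\lesssim P\|b\|_{L^2}\|\nabla b\|_{L^2}$. So $\|(n^j-n)_\ro\|_2^2\lesssim P$, and it suffices to take $j=k=1$.

We have $\|n(\cdot+t)-n\|_{L^2}^2\lesssim\min\{|t|,|t|^2/\la\}$. Hence each dyadic range of $|z|$ contributes $O(1)$ to $\sum|z||\check n(z)|^2$, and so does the whole range $|z|\ge1/\la$. In particular,
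\begin{equation}\label{half:eq}
\sum_z|z||\check n(z)|^2\lesssim L .
\end{equation}
The same argument proves \eqref{half:eq} on the torus. By \eqref{geom:eq}, $\ST(n,n)$ equals, up to $o(PL)$, the integral over $\partial\Lambda$ of
\[
P\sum_z|\bn_x\cdot z||\check n(z)|^2=\frac P{2\pi}\int_\R\|n(\cdot+t\bn_x)-n\|^2_{L^2}\,\frac{dt}{t^2}.
\]
For $\la\ll|t|\ll1$ we may replace $n$ by $\chi$, and $e(\xi+t\bn_x)-e(\xi)=t\bn_x\cdot\nabla h(\xi)+o(t)$. By the coarea formula the squared norm is
\[
(2\pi)^{-d}|t|\Bigl(\int_{\partial\Omega}|\bn_x\cdot\bn_\xi|\,dS_\xi+o(1)\Bigr).
\]
The remaining values of $t$ contribute $o(L)$ to the integral.
\end{proof}

The next lemma uses the identity of M.~Kac \cite{Kac}, which was applied to smooth symbols in \cite{Wid60}. If $s_j$ are the partial sums of a random permutation of real numbers $y_1,\dots,y_p$, it states that $\mathbb E\max\{0,s_1,\dots,s_p\}=\sum_j\mathbb E\max\{0,s_j\}/j$.

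\begin{lem}\label{kac:lem}
For $p\ge2$ we have $\ST(n,\dots,n)=\sum_{j=1}^{p-1}j^{-1}\ST(n^j,n^{p-j})+o(PL)$, with $p$ arguments on the left.
\end{lem}

\begin{proof}
Put
\[
\SR(f;b)=\ST(f,b,\dots,b)-\sum_{j=1}^{p-1}\frac{j\,\ST(fb^{j-1},b^{p-j})+(p-j)\,\ST(fb^{p-j-1},b^j)}{jp}.
\]
We have to estimate $\SR(n;n)=\sum_\nu\SR(\phi_\nu n;n)$. Fix $\nu$, and write $f=\phi_\nu n$, $\tau=\tau_\nu$,
\[
E(r)=\{\xi:\ |\xi-\xi_\nu|\le r\tau,\ \ \la+|e(\xi)|\ge\tau/r\}.
\]

\underline{Step 1. Localization.} Let $\Theta=1_A-1_B$, so that $b_\rd=(b+\Theta b\Theta)/2$. Averaging the bound $\|1_A(\cdot+z)-1_A\|^2\lesssim|z|P$ over $|z|\lesssim1/t$ gives $\int_{|\xi|\ge t}|\widehat{1_A}|^2\lesssim P/t$. So for momentum sets $E,F$ at distance at least $t$,
\[
\|1_E\Theta1_F\|_2^2\lesssim\min\{|E|,|F|\}\,P/t.
\]
Let $r'\gg r$ and $r''=(r')^{1/d}$. Split the complement of $E(r')$ by the sphere $|\xi-\xi_\nu|=r''\tau$. The outer part is at distance $\gtrsim r''\tau$ from $E(r)$. The inner part has measure $O((r'')^{d-1}\tau^d/r')$ and is at distance $\gtrsim\tau/r$. Thus
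\[
\|1_{E(r)}\Theta(1-1_{E(r')})\|_2^2\lesssim P\tau^{d-1}\,r^d/r''.
\]
Given $\delta>0$, choose $r_0<\dots<r_{2p}$, independent of $\nu$, so that $\supp f\subset E(r_0)$ and this quantity is at most $\delta P\tau^{d-1}$ for consecutive radii. Let $Y$ be a product of multipliers bounded by one and of at most $2p$ factors $\Theta$. Inserting the projections $1_{E(r_i)}$ after the factors $\Theta$, we get
\begin{equation}\label{word:eq}
\|1_{E(r_0)}Y(1-1_{E(r_{2p})})\|_2^2\lesssim\delta P\tau^{d-1}.
\end{equation}
Let $\psi$ be the sum of all Whitney functions whose supports meet $E(r_{2p})$, and let $b=\psi n$. Then $fn=fb$. So $\SR(f;n)-\SR(f;b)$ is a combination of $O(1)$ traces $\tr fY(n-b)Y'$, with $Y,Y'$ as above. By \eqref{word:eq} it is $O(\delta P\tau^{d-1})$.

\underline{Step 2. Smooth symbols.} The kernels of $f$ and $b$ are bounded by $C_\delta\tau^d\langle\tau z\rangle^{-s_0}$. Insert \eqref{geom:eq} into each term of $\SR(f;b)$. By cyclicity, the weight $\check f(z_1)\check b(z_2)\cdots\check b(z_p)$ may be symmetrized. Kac's identity, applied to $y_i=\pm\bn_x\cdot z_i$, then shows that the main terms cancel. The errors give
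\[
|\SR(f;b)|\le C_\delta P\tau^{d-1}\bigl(\tau+\varpi_1(1/(\tau\alpha))\bigr),
\]
where $\varpi_1$ has the same properties as $\varpi$.

Now sum over $\nu$. Since $\tau\alpha\ge\tau/\la$, we obtain $|\SR(n;n)|\lesssim\delta PL+o(PL)$, and $\delta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free:thm}]
Put
\[
U(f)=\int_0^1\frac{f(t)-tf(1)-(1-t)f(0)}{t(1-t)}\,dt .
\]
As $U(t^p)=-\sum_{j<p}1/j$, the two lemmas give
\begin{equation}\label{poly:eq}
\tr[f(n_\rd)-f(n)]=\bigl(2U(f)\GV_1+o(1)\bigr)PL
\end{equation}
for polynomials. We extend this formula as in \cite{Sob17}, now on the torus. For convex $f$ the left-hand side is non-positive. So for $f\in C^2[0,1]$ it is bounded by $\|f''\|_\infty\|n_\ro\|_2^2\lesssim\|f''\|_\infty PL$, and \eqref{poly:eq} extends to $C^2$. Finally, write $\eta$ as the sum of a $C^2$-function and two pieces supported within distance $r$ of $0$ and of $1$. By Proposition \ref{sob:prop} and Lemma \ref{schatten:lem}(1), these pieces contribute $O(r^{1/8}PL)$. Let $r\to0$, and use $U(\eta)=\pi^2/3$.
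\end{proof}

\section{Operator bounds for graphs}\label{graph:sect}

In this section we assume only that $e$ is real and $\|e-h\|_{C^1}\le L^{-1}$. Let $\la^2\le\mu\le2$ and $D\ge1$. We call $b$ a \textit{$(\mu,D)$-multiplier} if
\[
|b|\le1,\qquad|\nabla b|\le D/\mu,\qquad\supp b\subset\{|e|\le2\mu\}.
\]

\subsection{A weighted space}
Put $\|f\|_*^2=\sum_x\langle x\rangle|f(x)|^2$. This is the $H^{1/2}$-norm of $\hat f$.

\begin{lem}\label{weight:lem}
We have $\int_{|e|\le2\mu}|\hat f|^2\lesssim\mu L\|f\|_*^2$. For a $(\mu,D)$-multiplier, $\|bf\|_*\lesssim DL\|f\|_*$.
\end{lem}

\begin{proof}
The shell is a union of $O(1)$ sets, each of which meets every line parallel to a certain axis $i$ in measure $O(\mu)$. Split $f$ at $|x_i|=1/\mu$. The outer part has squared norm at most $\mu\|f\|_*^2$. For the inner part, the square of the supremum of $\hat f$ over such a line has mean $O(L\|f\|_*^2)$ over the lines, by the Cauchy--Schwarz inequality. This gives the first bound.

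For the second we use
\[
\|f\|_*^2\asymp\|f\|^2+\iint\frac{|\hat f(\xi)-\hat f(\xi')|^2}{|\xi-\xi'|^{d+1}}\,d\xi\,d\xi',
\qquad
\int\frac{|b(\xi)-b(\xi')|^2}{|\xi-\xi'|^{d+1}}\,d\xi'\lesssim\frac D{\mu+|e(\xi)|}.
\]
By the first bound, summed over dyadic shells, $\int|\hat f|^2(\mu+|e|)^{-1}\lesssim L^2\|f\|_*^2$.
\end{proof}

\subsection{Fields}
Consider several mutually anticommuting copies of the fermion algebra, which we call \textit{species}. A \textit{field} is a family $F=(F_x)$ of odd elements built from a specified set of species. We write $[F]\le t$ if there is a matrix $Q=(Q_{xy})$, with even entries built from the same species, such that
\begin{equation}\label{field:eq}
-Q\le\bigl(\{F_x,F_y^*\}\bigr)_{xy}\le Q,\qquad
Q\le t^2\bigl(\langle x-z\rangle\delta_{xy}\bigr)_{xy}\quad\text{for every }z.
\end{equation}
Bounding an odd operator by its anticommutator is a familiar device, see e.g. \cite{Chr}. The advantage of \eqref{field:eq} is that it is stable under products.

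\begin{lem}\label{field:lem}
\begin{enumerate}
\item $\|F_x\|\le[F]$. Multiplying $F_x$ by scalars of modulus at most one does not increase $[F]$.
\item If $F_x=a_\sigma(b\delta_x)$ or $a^*_\sigma(b\delta_x)$, where $|b|\le1$ and $b$ is supported in $\{|e|\le2\mu\}$, then $[F]^2\lesssim\mu L$.
\item If $b$ is a $(\mu,D)$-multiplier and $F'_x=\sum_y\check b(\pm(x-y))F_y$, then $[F']\lesssim DL[F]$.
\item If $F^1,F^2,F^3$ use disjoint sets of species and $F_x=F^1_xF^2_xF^3_x$, then $[F]\le\sqrt7\,[F^1][F^2][F^3]$.
\end{enumerate}
\end{lem}

\begin{proof}
Taking $z=x$ gives $F_xF_x^*\le Q_{xx}\le t^2$, and the rest of (1) is clear. In (2) the matrix of anticommutators is the multiplier $|b|^2$ or its transpose. In (3) we conjugate $Q$ by the convolution. So (2) and (3) follow from Lemma \ref{weight:lem}.

For (4), denote the entrywise product of matrices by $\circ$. Even elements built from different species commute. Hence, as in Schur's theorem, the entrywise product of positive matrices of such elements is positive. It follows that $\pm S^i\le Q^i$, $i=1,2$, implies $\pm S^1\circ S^2\le Q^1\circ Q^2$, because
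\[
2(Q^1\circ Q^2\pm S^1\circ S^2)=(Q^1+S^1)\circ(Q^2\pm S^2)+(Q^1-S^1)\circ(Q^2\mp S^2).
\]
Let $S^i_{xy}=\{F^i_x,F^{i*}_y\}$ and $G^i_{xy}=F^i_xF^{i*}_y$. The matrices $G^i$ are positive, and
\[
\bigl(\{F_x,F_y^*\}\bigr)=G^1\circ G^2\circ G^3+(S^1-G^1)\circ(S^2-G^2)\circ(S^3-G^3).
\]
After cancellation seven terms remain, each with at least one factor $S^i$. Define $Q$ by replacing each $S^i$ with $Q^i$ and each sign with a plus. In each term bound one factor $Q^i$ by the diagonal matrix in \eqref{field:eq}. Then only the diagonal entries of the other two factors remain, and these are bounded by the corresponding $[F^j]^2$.
\end{proof}

\subsection{Graphs}
A \textit{graph of order $k$} is a connected graph with $k$ vertices, one of which is the root. Each vertex has four half-edges, each marked with a spin and with $a$ or $a^*$. Some half-edges are joined in pairs, an $a$ with an $a^*$ of the same spin, to form \textit{lines}. The others are \textit{legs}. Every line and leg $\ell$ has its own variable $\xi_\ell$, and a \textit{symbol} is a function $\Phi$ of all these variables. For $\Phi=\prod b_\ell(\xi_\ell)$ put
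\begin{equation}\label{graph:eq}
\CD_x=\sum_{(x_v):\ x_{\rm root}=x}\ \prod_{\text{lines }\ell=(v,v')}\check b_\ell(x_v-x_{v'})\ :\!\prod_{\text{legs }\ell}\psi_\ell\!:\,,
\qquad \CD=\sum_x\CD_x.
\end{equation}
Here $v$ is the $a$-end of a line, and a leg at the vertex $v$ stands for $\psi_\ell=a_\sigma^*(b_\ell\delta_{x_v})$ or $a_\sigma(\bar b_\ell\delta_{x_v})$. The definition extends to all symbols by linearity.

The colons denote Wick ordering with respect to the quasi-free state $\langle\,\cdot\,\rangle_p$ with a symbol $0\le p\le1$. Thus $:\!\psi_1\cdots\psi_m\!:$ is the signed sum, over partial pairings, of the ordered products of the unpaired operators, each pair $i<j$ contributing $-\langle\psi_i\psi_j\rangle_p$.

\begin{thm}\label{graph:thm}
Let each $b_\ell$ be a $(\mu_\ell,D)$-multiplier, and let $\CT$ be any spanning tree. Then
\begin{equation}\label{graphbound:eq}
\|\CD_x\|\le(CkDL)^{4k}\prod_{\text{\rm lines }\ell\notin\CT}\mu_\ell\ \prod_{\text{\rm legs }\ell}\mu_\ell^{1/2}.
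\end{equation}
Suppose that one or two legs are deleted. Let $\CD(y,y')$ be the sum over all positions with the vertices that carried these legs fixed at $y,y'$ (a diagonal matrix if there is only one such vertex). Then the operator matrix $(\CD(y,y'))$ obeys the same norm bound, without the factors of the deleted legs. These bounds persist if each vertex is given a factor $u_v(x_v)$ with $|u_v|\le1$.
\end{thm}

\begin{proof}
\underline{Step 1. Reduction to a tree with independent legs.} Let $m\le4k$ be the number of legs. Take species $a^{(1)},\dots,a^{(m)}$, and write $\sqrt m\,a^{(i)}=\bar a+\tilde a^{(i)}$, where $\bar a=m^{-1/2}\sum_ia^{(i)}$. The operators $\tilde a^{(i)}$ belong to the modes orthogonal to $\bar a$. Put these modes in the quasi-free state with symbol $p$. For $i\ne j$ the contraction of $\tilde\psi^{(i)}_i$ with $\tilde\psi_j^{(j)}$ is $-\langle\psi_i\psi_j\rangle_p$. So the partial expectation maps $m^{m/2}\psi_1^{(1)}\cdots\psi_m^{(m)}$ to the Wick product of the $\psi_i$ in the species $\bar a$.

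For a line outside $\CT$ write $\check b(x-y)=(b'\delta_x,b''\delta_y)$, where $|b'|=|b''|=|b|^{1/2}$. This is twice the expectation of $a'(b'\delta_x)\,a''(b''\delta_y)^*$, for two new species $a',a''$ in the quasi-free state whose one-body density matrix is the projection onto $(1,-1)$. So the line may be cut into two legs at the cost of a factor $2$.

Partial expectations in even states are completely contractive. Hence it suffices to treat a tree in which every leg has its own species. The order of the legs now affects only an overall sign.

\underline{Step 2. Trees.} Remove a vertex. Each of its half-edges leads to a leg or to a branch, and every vertex of a branch has three descendants. By induction and Lemma \ref{field:lem}, each branch is a field. Its bound is the product of $C(\mu_\ell L)^{1/2}$ over its legs, $CDL$ over its lines, and $\sqrt7$ over its vertices. The operator at the root is a product of four such fields, which gives \eqref{graphbound:eq}.

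If legs have been deleted, follow the path in $\CT$ between the vertices that carried them. The matrix becomes a product $Y_1b_1Y_2\cdots b_{j-1}Y_j$. Here the $b_i$ are the convolutions along the path, of norm at most one, and the $Y_i$ are diagonal matrices whose entries are products of fields. This gives the second bound. Vertex factors are covered by Lemma \ref{field:lem}(1).
\end{proof}

\section{The normal form}\label{normal:sect}

\subsection{Statement}
Let $\vartheta\ge\la$. A state with one-body density matrix $\gamma$ is called \textit{$\vartheta$-cold} if the following holds for every $(\mu,D)$-multiplier $b$, and for $f=b\delta_x$ with any site and spin:
\begin{equation}\label{cold:eq}
\begin{aligned}
(f,\gamma f)&\le D^2\vartheta^2/\mu&&\text{if }e\ge\mu/2\text{ on }\supp b,\\
(f,(1-\gamma)f)&\le D^2\vartheta^2/\mu&&\text{if }e\le-\mu/2\text{ on }\supp b.
\end{aligned}
\end{equation}
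The state need not be translation invariant.

\begin{thm}\label{normal:thm}
Under the conditions of Theorem \ref{comp:thm} there are a function $e$ satisfying Condition \ref{e:cond} and a unitary operator $W$, commuting with the translations and the two particle numbers, such that
\[
WHW^*=d\Gamma(e)+R+{\rm const}
\]
and the following statements hold.
\begin{enumerate}
\item If $\om$ is $\vartheta$-cold, then $|\om(R)|\le L^{-1}\vartheta^2K^d$.
\item If $\om,\om'$ are $\vartheta$-cold and coincide on every ball disjoint from a set $X$, then $|\om(R)-\om'(R)|\le\vartheta^2|X^{1/\la}|$.
\item For every state $\om$ we have $|\RS((W\om W^*)_A)-\RS(\om_A)|\lesssim P$, and the same is true for $B$.
\end{enumerate}
\end{thm}

\subsection{The algorithm}
Put
\[
M=L^{20},\qquad N=\lceil L\rceil,\qquad\ep_j=M^{-j},\qquad r_j=1/\ep_{j+1},
\]
and let $J\le L$ be the first index with $\ep_J\le\la$. Fix $\delta=L^{-C_1}$ with $C_1=C_1(d)$ large, and then take $\kappa$ so small that $1/\kappa\gg C_1$. Constants denoted by $C$ do not depend on $C_1$ or $\kappa$. Let $\theta$ be a non-increasing function of Gevrey class $2$, equal to $1$ for $t\le1$ and to $0$ for $t\ge2$.

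A \textit{diagram} is a graph with a symbol and a numerical coefficient, identified with the operator $\CD$ of \eqref{graph:eq}. Additive constants, and so diagrams without legs, are dropped. There are stages $j=0,\dots,J-1$. Stage $j$ starts from
\[
H_j=d\Gamma(e_j)+\CW_j,
\]
where $\CW_j$ is a sum of diagrams of order at most $N$, Wick ordered with respect to $p_{j-1}$, and
\begin{equation}\label{ind:eq}
\deg e_j\le r_j,\qquad\|e_j-h\|_{C^1}\le L^{-1},\qquad|e_j-e_i|\le\ep_{i+1}/8\quad(i\le j).
\end{equation}
Initially $e_0=h$, $p_{-1}=0$ and $\CW_0=gV$. The symbols of these bare vertices are products of fixed exponentials.

For a leg put $w_\ell=e_j(\xi_\ell)$ if it is marked $a^*$, and $w_\ell=-e_j(\xi_\ell)$ if it is marked $a$. Commutation with $d\Gamma(e_j)$ multiplies a symbol by $w=\sum_{\rm legs}w_\ell$. Define
\begin{gather*}
\chi_j^\pm=\prod_{\rm legs}\theta(\pm w_\ell/\ep_j),\qquad
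\tilde\chi_j^\pm=\prod_{\rm legs}\theta(\pm w_\ell/\ep_{j+1}),\\
\Pi_j=(1-\chi_j^+)\tilde\chi_j^-+(1-\chi_j^-)\tilde\chi_j^+ .
\end{gather*}
Thus $\Pi_j$ selects terms that create an excitation above $\ep_j$ and destroy none much above $\ep_{j+1}$, and the adjoints of such terms. Each stage has three steps.

\underline{Step 1. Reordering.} Put $p_j=\theta(3/2+2e_j/\ep_{j+1})$, and rewrite $\CW_j$ in the Wick order for $p_j$. Each diagram is kept, and new ones appear in which pairs of its legs are joined by lines with the factor $p_j-p_{j-1}$. Call the result $\CW$.

\underline{Step 2. Conjugation.} By Wick's theorem, the commutator of two diagrams is a signed sum of diagrams in which at least one leg of the first is joined to a leg of the second. Each new line has the factor $p_j$ or $1-p_j$. Define $\CY$ and $G=G_j$, by induction on the order, from
\begin{equation}\label{lie:eq}
G=\frac{\Pi_j}{w}\,\CY,\qquad
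\CY=\biggl[\CW+\sum_{i=1}^{N-1}\ad_G^i\Bigl(\frac{\CW}{i!}-\frac{\Pi_j\CY}{(i+1)!}\Bigr)\biggr]_{\text{order}\,\le N}.
\end{equation}
The denominator does not vanish, by \eqref{supp:eq} below. Since $[G,d\Gamma(e_j)]=-\Pi_j\CY$, Taylor's formula gives
\begin{align*}
e^GH_je^{-G}&=d\Gamma(e_j)+e^G\CW e^{-G}-\int_0^1e^{tG}(\Pi_j\CY)e^{-tG}dt\\
&=d\Gamma(e_j)+(1-\Pi_j)\CY+\CE_j.
\end{align*}
The error $\CE_j$ consists of diagrams of orders in $(N,2N^2]$. Some of them are conjugated by $e^{tG}$ and integrated over $t\in[0,1]$ with a weight bounded by one.

\underline{Step 3. The new dispersion.} A diagram is \textit{born} at the stage at which its last line is created. Bare vertices are born at stage $0$. In $(1-\Pi_j)\CY$, multiply every two-legged diagram born at stage $j$ by $(1-\chi_j^+)(1-\chi_j^-)$, and call the result $\CW_{j+1}$. The part removed is $d\Gamma(\beta_j)$ for some multiplier $\beta_j$. Both legs have the same momentum, so $\beta_j$ is supported in $\{|e_j|\le2\ep_j\}$. Let $\nu_j$ be the trigonometric polynomial obtained by restricting $\check\beta_j$ to $|z|\le r_{j+1}$. Put $e_{j+1}=e_j+\nu_j$, and add $d\Gamma(\beta_j-\nu_j)$ to $\CE_j$.

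\smallskip
Taking the adjoint reverses the signs of all $w_\ell$. Hence these operations preserve self-adjointness order by order, and $G_j^*=-G_j$. They also preserve the symmetries in Condition \ref{model:cond}. In particular, $\beta_j$ is real and independent of the spin.

A diagram of order $k\le2N^2$ is determined by a binary tree of commutators, the types of its vertices, the pairing of its half-edges, and a label with $O(J)$ values for each node of the tree and each line. Therefore
\begin{equation}\label{count:eq}
\text{there are at most $L^{Ck}$ diagrams of order $k$, with coefficients at most $(C|g|)^k$.}
\end{equation}

\subsection{Power counting}
Fix $j\le J$, assume \eqref{ind:eq}, and put $e=e_j$. We measure the energies at all stages $i\le j$ with this one function. Let $m^+$ and $m^-$ be the largest positive part and the largest negative part of the numbers $\pm e(\xi_\ell)$ over the legs, with the signs as in $w_\ell$. By \eqref{ind:eq} and $M\gg N$, on the support of the first term of $\Pi_i$ we have
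\begin{equation}\label{supp:eq}
m^+\ge\ep_i/2,\qquad m^-\le3\ep_{i+1},\qquad w\ge m^+/2,
\end{equation}
where $w$ is the denominator of stage $i$. Conversely,
\begin{equation}\label{one:eq}
\Pi_i=1\quad\text{if }m^+\ge3\ep_i\text{ and }m^-\le\ep_{i+1}/2.
\end{equation}
The same holds with $m^+$ and $m^-$ exchanged and $w$ replaced by $-w$.

Put $m_i^\pm=\max\{m^\pm,\ep_i\}$ and $\bar\mu_\ell=\max\{|e(\xi_\ell)|,\ep_i\}$. For each division by $w$ in the history of a diagram, let $\Delta$ be the set of variables that were legs at that time, and let $m_\Delta=\max_{\ell\in\Delta}|e(\xi_\ell)|$. The \textit{weight} of the diagram is the function
\[
\wt_i=\prod_\Delta\frac1{m_\Delta}\ \prod_{\rm legs}\bar\mu_\ell^{1/2}\ \min_{\CT}\prod_{\text{lines }\ell\notin\CT}\bar\mu_\ell,
\]
where $\CT$ runs over the spanning trees. It is non-increasing in $i$.

\begin{lem}\label{power:lem}
Let a diagram have $l$ lines. The following bounds hold wherever its symbol is non-zero.
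\begin{enumerate}
\item If it is born at stage $i$, then $\wt_i\le M^{12l}m_i^+m_i^-$.
\item If it belongs to $\CW_i$, then $\wt_i\le M^{12l+5}m_i^+m_i^-$.
\item If it belongs to $G_i$, then $\wt_i\le2M^{12l+5}\ep_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (2) is clear for $i=0$. We show that (2) for $i$ implies (1) and (3) for $i$. Say that a diagram has \textit{constant} $c$ if $\wt_i\le c\,m_i^+m_i^-$.

The lines of Step 1 are supported in $\{|e|\le\ep_i\}$. Creating them changes neither $m_i^\pm$ nor the product of the $\bar\mu$'s, so the constant is preserved.

Let $\CD'$ be obtained by applying $\Pi_i/w$ to a diagram with constant $c'$. Consider a point where, say, \eqref{supp:eq} holds. Then $m_i^-=\ep_i$ and $m_i^+\le2m^+$, so $\wt_i(\CD')\le2c'\ep_i$. Let $\CD''$ have constant $c''$, and let $\CD$ be a term of $[\CD',\CD'']$. Let $\mu$ be the largest $\bar\mu_\ell$ among the new lines. Using this line to join the two trees, we get
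\[
\wt_i(\CD)\le\frac{\wt_i(\CD')\wt_i(\CD'')}{\mu}\le2c'c''\,\frac{\ep_i}{\mu}\,m_i^+(\CD'')\,m_i^-(\CD'').
\]
The two ends of a line have opposite values of $\pm e(\xi_\ell)$, and all legs of $\CD'$ have $\pm e(\xi_\ell)\ge-\ep_i$. So no leg of $\CD''$ with $\pm e(\xi_\ell)>\ep_i$ is contracted, and $m_i^+(\CD'')\le m_i^+(\CD)$. Moreover,
\[
\ep_i\,m_i^-(\CD'')/\mu\le m_i^-(\CD).
\]
Indeed, if the leg realizing $m^-(\CD'')$ is contracted, then $\mu\ge m_i^-(\CD'')$. If it is not, then $m_i^-(\CD)\ge m_i^-(\CD'')$, while $\mu\ge\ep_i$. Thus $\CD$ has constant $2c'c''$.

So a diagram built from $k$ diagrams of $\CW_i$, with $l_0$ lines among them, has constant $2^{k-1}M^{12l_0+5k}$. If it is born at stage $i$, it has at least $\max\{1,k-1\}$ new lines. This proves (1) and (3).

It remains to deduce (2) from (1) for the earlier stages. Let a diagram of $\CW_i$ be born at stage $i_0<i$. Put $c=M^{12l}$, and suppose that $m^-\le m^+$. If $m^->\ep_{i_0+1}/2$, then
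\[
\wt_i\le\wt_{i_0}\le4M^2c\,m^+m^- .
\]
By Step 3 this case covers all two-legged diagrams. Otherwise there are at least four legs. Let $s\in[i_0,i-1]$ be the largest index with $m^-\le\ep_{s+1}/2$. The symbol contains the factor $1-\Pi_s$, so $m^+<3\ep_s$ by \eqref{one:eq}. Maximality of $s$ gives $\ep_s\le2M^2m_i^-$. In passing from $\wt_{i_0}$ to $\wt_i$, the number $\bar\mu_\ell$ of each leg is multiplied by at most $\min\{1,3\ep_s/\ep_{i_0}\}$. Using four legs, we get
\[
\wt_i\le(3\ep_s/\ep_{i_0})^2\cdot9c\,\ep_{i_0}^2\le324M^4c\,(m_i^-)^2\le M^5c\,m_i^+m_i^- .\qedhere
\]
\end{proof}

\subsection{Norm bounds and locality}
The cutoffs of successive stages are nested. Therefore
\begin{equation}\label{tele:eq}
\prod_{s=i}^{i'}(1-\Pi_s)=1-\Pi_i-\sum_{i<s\le i'}\sum_\pm(\chi^\pm_{s-1}-\chi_s^\pm)\,\tilde\chi_s^\mp .
\end{equation}
A symbol of order $k$ contains $O(k)$ factors of this type or of the other types introduced above. So it is a signed sum of at most $L^{Ck}$ products. Each product consists of $O(k^2)$ one-variable factors bounded by one, with $O(k)$ of them for each variable, and of at most $k$ factors $1/w$.

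Fix a function $\varphi$ with $\varphi(t)=1/t$ for $|t|\ge1$ and $|\hat\varphi(t)|\lesssim\exp(-c|t|^{1/2})$. An odd Gevrey extension of $1/t$ has this property. Before expanding a symbol we may replace each $1/w$ by $\varphi(w/\varsigma)/\varsigma$, where $\varsigma$ is any lower bound for $|w|$ on its support.

In each variable take the partition of unity formed by $\theta(|e|/\ep_j)$, to which we assign the scale $\mu=\ep_j$, and by the positive-energy and negative-energy halves of $\theta(|e|/\mu)-\theta(2|e|/\mu)$, where $\mu=2\ep_j,4\ep_j,\dots$. The products of these functions are called \textit{boxes}. There are at most $L^{Ck}$ of them.

\begin{lem}\label{box:lem}
Let $\Phi$ be the symbol of a diagram of order $k$ that occurs at stage $j$, or in $\CW_j$. Let $\zeta$ be a box with scales $\mu_\ell$, and let $\zeta\Phi\ne0$ at a point $\xi^0$. Then $\zeta\Phi=\int\prod_\ell b_{\ell,t}\,d\pi(t)$, where $b_{\ell,t}$ is a $(\mu_\ell,D_t)$-multiplier supported in the corresponding part of the box, and
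\[
\int D_t^{6k}\,d|\pi|(t)\le L^{Ck}\prod_\Delta m_\Delta(\xi^0)^{-1}.
\]
Consequently, the bounds of Theorem \ref{graph:thm} hold for $\zeta\Phi$ with the right-hand side of \eqref{graphbound:eq} replaced by $L^{Ck}\wt_j(\xi^0)$.
\end{lem}

\begin{proof}
Let $\mu_\Delta=\max_{\ell\in\Delta}\mu_\ell$. By \eqref{supp:eq}, on the support of $\zeta\Phi$ we have $m_\Delta\asymp\mu_\Delta$ and $|w|\ge\mu_\Delta/4$. Take $\varsigma=\mu_\Delta/4$, and write $\varphi$ as a Fourier integral with variable $t_\Delta$. Since $w$ is a sum of one-variable functions, we obtain products of one-variable factors. The exponentials have gradients $O(|t_\Delta|/\mu_\ell)$. A cutoff or an ordering factor of stage $i$ has gradient $O(1/\ep_{i+1})$, supported where $|e|\lesssim\ep_i$, so on the box this gradient is $O(M/\mu_\ell)$. Thus we can take $D_t=CM(k+\sum|t_\Delta|)$. The decay of $\hat\varphi$ gives the bound for the moment, since $k\le2N^2$. For the last statement, use the tree that realizes the minimum in $\wt_j(\xi^0)$.
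\end{proof}

\begin{lem}\label{local:lem}
Expand $\CD_x$ in monomials in the operators $a_{y\sigma},a^*_{y\sigma}$, for all diagrams at stage $j$ or in $\CW_j$, with or without boxes. The sum of the moduli of all coefficients is at most $\exp(L^6)$. For $r\ge r_{j+1}$, the terms having a vertex or an operator at distance more than $r$ from $x$ contribute to this sum at most
\begin{equation}\label{tail:eq}
\exp\bigl(-L^6(r/r_{j+1})^{1/3}\bigr).
\end{equation}
\end{lem}

\begin{proof}
Regard symbols as functions on products of $\mathbb T^d$, with the norm
\[
\|\Phi\|'=\sum_z|\check\Phi(z)|\exp\sum_\ell(|z_\ell|/r_j)^{1/3}.
\]
This norm is submultiplicative, and does not increase when two variables are identified. For $i\le j$ we have $\deg e_i\le r_j$ and $|\nabla e_i|\lesssim1$. By Bernstein's inequality, $|\operatorname{Im}e_i(\xi+\mathrm iy)|\lesssim|y|$ for $|y|\le1/r_j$. So the Fourier coefficients of $\exp(\mathrm ite_i)$ are bounded by $\min\{1,\exp((C|t|-|z|)/r_j)\}$, and
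\[
\|\exp(\mathrm ite_i)\|'\le Cr_j^d\exp\bigl(C(|t|/r_j)^{1/3}\bigr).
\]
Every cutoff, ordering factor and box factor is a Gevrey function of some $e_i$ on a scale $\gtrsim1/r_j$, which we may cut off outside the range of $e_i$. By Fourier inversion its norm is at most $e^{CL}$. A denominator of stage $i$ involves $O(N)$ variables. Taking $\varsigma=\ep_i/4$, we bound its norm by
\[
e^{CL^2}\int\exp(-c|t|^{1/2}+CN|t|^{1/3})\,dt\le e^{CL^3}.
\]
As $k\lesssim L^2$, it follows that $\|\Phi\|'\le e^{CL^5}$. Summing over diagrams and boxes, and expanding the Wick products, preserves a bound of this form.

The graph is connected, so $x$ and the vectors $z_\ell$ determine all positions. The terms reaching beyond distance $r$ thus contribute at most $\exp(L^6-(r/r_j)^{1/3})$. This implies \eqref{tail:eq}, because $M^{1/3}\ge2L^6$.
\end{proof}

\subsection{Two facts about unitary evolutions}
The first is the Lieb--Robinson bound for fermions, together with the approximation by conditional expectations, see \cite[Sections 3 and 4]{NSY}.

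\begin{prop}\label{LR:prop}
Let $\mathsf f(r)=\langle r\rangle^{-d-1}\exp(-(r/r_*)^{1/3})$, $r_*\ge1$. Consider a time-dependent Hamiltonian $\sum_Z\Psi(Z)$, with even terms supported in the sets $Z$, such that $\sum_{Z\ni x,y}\|\Psi(Z)\|\le\mathsf v\,\mathsf f(|x-y|)$. Let $Y$ be even and supported in $Z\subset Z'$. Then its evolution at time $t$ is within
\[
C\|Y\|e^{C\mathsf v|t|}\sum_{x\in Z,\,y\notin Z'}\mathsf f(|x-y|)
\]
of an operator supported in $Z'$. The constant $C$ depends only on $d$.
\end{prop}

The second is our variant of the theorem of \cite{VMV}.

\begin{lem}\label{SIE:lem}
Let $G=-G^*=G_A\otimes1+1\otimes G_B+G'$ act on a tensor product of finite-dimensional spaces. Suppose that $\|G'\|\le s$ and $G'=\sum X_i\otimes Y_i$, with $\sum\|X_i\|\|Y_i\|\le s\,e^{t}$, $t\ge1$. Then for every state $\om$,
\[
|\RS((e^G\om e^{-G})_A)-\RS(\om_A)|\le6st.
\]
\end{lem}

\begin{proof}
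By continuity we may assume that $\om$ is faithful. The derivative of $\RS(\om_A)$ along the flow is $f'(0)$, where $f(z)=\tr(\om\,\om_A^{-z}G'\om_A^z)$, since $G_A$ and $G_B$ do not contribute. On the imaginary axis $|f|\le s$. By purification, $\tr_B(\om(1\otimes Y_i))=\om_A^{1/2}Y_i'\om_A^{1/2}$ with $\|Y_i'\|\le\|Y_i\|$. Hence
\[
f(z)=\sum_i\tr\bigl(Y_i'\om_A^{1/2-z}X_i\om_A^{1/2+z}\bigr),
\]
and H\"older's inequality gives $|f|\le se^t$ for $|\operatorname{Re}z|\le1/2$. By the three lines theorem, $|f(z)|\le s\exp(2t|\operatorname{Re}z|)$. Cauchy's estimate on the circle of radius $1/(2t)$ gives $|f'(0)|\le6st$.
\end{proof}

\subsection{Proof of Theorem \ref{normal:thm}}
We choose $\kappa$ so that $|g|L^C\le\delta^2$ for all the constants $C$ in \eqref{count:eq} and in Lemmas \ref{power:lem}, \ref{box:lem}, and for their sums. Then the sums over orders below are dominated by geometric series.

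\underline{Step 1. The dispersion.} To estimate $\beta_j$, delete both legs in Lemma \ref{box:lem}. At a point with $|e_j|\le2\ep_j$ only boxes in which both legs have scale $\asymp\ep_j$ contribute. For them $\wt_j\lesssim M^{12l}\ep_j^2$, by Lemma \ref{power:lem}(1). Hence $|\beta_j|\le\delta\ep_j$.

By Lemma \ref{local:lem}, $|\beta_j-\nu_j|\le\exp(-L^6)$ on the dual lattice. Since $\deg\nu_j\le M^2/\ep_j\ll K$, Bernstein's inequality gives
\[
|\nabla^i\nu_j|\lesssim\delta M^{2i}\ep_j^{1-i}\quad\text{on }\mathbb T^d,\qquad0\le i\le s_0.
\]
The support of $\beta_j$ has measure $O(\ep_j)$, so also $\|\nu_j\|_{L^2}\lesssim\delta\ep_j^{3/2}$. Recall that $\ep_j>\la$ for $j<J$. For $C_1$ large these bounds give \eqref{ind:eq} for $j+1$, and they show that $e=e_J$ satisfies Condition \ref{e:cond}.

Put $W=e^{G_{J-1}}\cdots e^{G_0}$. Then $R=\CW_J+\CE$, where $\CE$ is the sum of the errors $\CE_j$, each conjugated by the later unitaries.

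\underline{Step 2. Proof of (3).} By Lemmas \ref{power:lem}(3) and \ref{box:lem}, $G_j=\sum_xG_{j,x}$ with $\|G_{j,x}\|\le\delta\ep_j$. Let $G'$ consist of all $G_{j,x}$ with $x\in(\partial A)^{r_{j+1}}$, and of those monomials of the other $G_{j,x}$ that reach the opposite side of the partition. The remainder is a sum of even operators supported in $A$ or in $B$.

We have $r_{j+1}=M^2/\ep_j\le M^2\alpha$. By \eqref{layer:eq} and \eqref{tail:eq},
\[
\|G'\|\lesssim\delta M^{2d}P,\qquad\text{so that}\qquad\|G'\|\le L^{-7}P .
\]
The sum of the moduli of the coefficients of $G'$ is at most $P\exp(2L^6)$. After a Jordan--Wigner transformation each monomial is a tensor product of two contractions. So Lemma \ref{SIE:lem} applies with $s=L^{-7}P$ and $t=3L^6$. Each of the $J\le L$ stages changes the entropy of $A$, and likewise of $B$, by $O(P/L)$.

\underline{Step 3. The error $\CE$.} Write $\CE=\sum_x\CE_x$. Its diagrams have order greater than $N$, and $m_j^\pm\le1$. Hence $\|\CE_x\|\le L^{-L}=\la^{\log L}$.

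Put $r_*=r_{J+1}\le M^3/\la$. By Lemma \ref{local:lem}, the generators satisfy the hypothesis of Proposition \ref{LR:prop} with $\mathsf v\le r_*^C$, and the total time is at most $J$. Approximate the unconjugated error by an operator in the ball of radius $r/2$, using \eqref{tail:eq}, and apply the proposition. We find that for $r\ge\la^{-C}$ the operator $\CE_x$ is within $r^{-d-4}$ of an operator supported in the ball of radius $r$ about $x$. So for the states in (2),
\[
|\om(\CE)-\om'(\CE)|\lesssim|X|\bigl(\la^{-Cd}\la^{\log L}+\la^4\bigr)\lesssim\la^3|X|.
\]
Clearly $\|\CE\|\le\la^3K^d$.

\underline{Step 4. The term $\CW_J$.} We claim that for a $\vartheta$-cold state and any set $Y$,
\begin{equation}\label{form:eq}
\Bigl|\sum_{x\in Y}\om(\CW_{J,x})\Bigr|\lesssim\delta\vartheta^2|Y^{r_*}|.
\end{equation}
Consider one diagram, one box and a point $\xi^0$ as in Lemma \ref{box:lem}. The restriction $x\in Y$ is a vertex factor.

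Suppose first that both $m^+$ and $m^-$ exceed $2\ep_J$ at $\xi^0$. The two legs that realize them have scales $\mu_\pm\asymp m^\pm$, and lie in shells where $p_{J-1}=\chi$. By \eqref{tail:eq} we may restrict their vertices $y,y'$ to $Y^{r_*}$, at a total cost $|Y|\exp(-L^6)$. In each product symbol of Lemma \ref{box:lem} these legs have the form $(\psi^+_y)^*$ and $\psi^-_{y'}$, where $\psi^\pm$ annihilate the state used for the Wick ordering. So they can be taken out of the Wick product, which becomes
\[
\pm\sum_{y,y'\in Y^{r_*}}(\psi^+_y)^*\,\CD(y,y')\,\psi^-_{y'}.
\]
By \eqref{cold:eq}, $\om((\psi_y^\pm)^*\psi^\pm_y)\le D_t^2\vartheta^2/\mu_\pm$. The Cauchy--Schwarz inequality and Lemma \ref{box:lem} bound the expectation by
\begin{equation}\label{piece:eq}
L^{Ck}\,\wt_J(\xi^0)\,\frac{\vartheta}{m_J^+}\,\frac{\vartheta}{m_J^-}\,|Y^{r_*}|.
\end{equation}
If one or both of $m^\pm$ are at most $2\ep_J$, we take out one leg or none. The bound \eqref{piece:eq} remains true, since the corresponding ratios $\vartheta/m_J^\pm$ are at least $1/2$. Now Lemma \ref{power:lem}(2) and \eqref{count:eq} give \eqref{form:eq}.

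Taking $Y=\Z_K^d$ proves (1). For (2) take $Y=X^{r_*}$, and note that $|Y^{r_*}|\lesssim M^{3d}|X^{1/\la}|$. For $x\notin Y$ the two states agree on the largest ball about $x$ that misses $X$. By \eqref{tail:eq}, these $x$ contribute $O(\la^3|X|)$ in total. \qed

\section{Proof of Theorem \ref{comp:thm}}\label{proof:sect}

Let $e$, $W$, $R$ be as in Theorem \ref{normal:thm}, and put $\rho'=W\rho W^*$. This is the Gibbs state, or a ground state, of $H'=d\Gamma(e)+R$. By Theorem \ref{normal:thm}(3), it suffices to prove Theorem \ref{comp:thm} for $\rho'$. In this section the one-particle space includes the spin, and traces and integrals include the sum over it.

\subsection{The excitation energy}
By symmetry, the one-body density matrix $\gamma'$ of $\rho'$ is a multiplier, diagonal in the spin. Put $E=\int|e||\gamma'-\chi|$. Then $\rho'$ is $\vartheta$-cold with $\vartheta^2=2E+\la^2$, and the Fermi sea, with density matrix $\chi$, is $\la$-cold. Compare the free energies of these two states. Theorem \ref{normal:thm}(1) gives
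\[
E\le K^{-d}\,T\,\RS(\rho')+2L^{-1}(E+\la^2).
\]
Use \eqref{gauss:eq} and the inequality $\eta(t)\le yt+e^{-y}$, with $t=|\gamma'-\chi|$ and $y=|e|/(2\la)$. Since $T\le\la$, this gives $K^{-d}T\,\RS(\rho')\le E/2+O(\la^2)$. Hence
\begin{equation}\label{energy:eq}
E\lesssim\la^2,\qquad\int|e||\gamma'-n|\lesssim\la^2,\qquad\int|\gamma'-n|\lesssim\la.
\end{equation}

\subsection{Mixing two states}
Let $X$, $u$, $v$ be as in Lemma \ref{schatten:lem}(2). Take two copies $a,\tilde a$ of the system in a product state $\om\otimes\tilde\om$, with density matrices $\gamma,\tilde\gamma$. The operators
\[
u(x)a_{x\sigma}+v(x)\tilde a_{x\sigma}\qquad\text{and}\qquad v(x)a_{x\sigma}-u(x)\tilde a_{x\sigma}
\]
form two new anticommuting copies. Let $\om_1,\om_2$ be the restrictions of the state to them. Their density matrices are $u\gamma u+v\tilde\gamma v$ and $v\gamma v+u\tilde\gamma u$. By subadditivity,
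\begin{equation}\label{sub:eq}
\RS(\om)+\RS(\tilde\om)\le\RS(\om_1)+\RS(\om_2).
\end{equation}
We record that by Lemma \ref{schatten:lem} and \eqref{energy:eq}, the operator $\gamma_2=v\gamma'v+unu$ satisfies
\begin{equation}\label{close:eq}
\|\gamma_2-n\|_q^q\le\|unu+vnv-n\|_q^q+\|v(\gamma'-n)v\|_q^q\lesssim P.
\end{equation}

\subsection{The case $\alpha T\le1$}
Here $\la=1/\alpha$. Take $X=A^{1/\la}$, with $v=1$ on $A$. Mix $\om=\rho'$ with the Fermi sea. The density matrix of $\om_2$ differs from the projection $\chi$ by
\[
(\gamma_2-n)+u(\chi-n)u-(\chi-n).
\]
As $1-u$ is supported in $X$, Lemma \ref{schatten:lem}(3) and \eqref{close:eq} show that the $q$-th power of its $q$-norm is $O(P)$. By \eqref{rot:eq} and \eqref{gauss:eq}, both $\RS(\om_2)$ and the right-hand side of \eqref{gauss:eq} for $\om_2$ are $O(P)$. The states $\om_2$ and $\rho'$ coincide on $A$. Hence
\[
\RS(\rho'_A)=\tr\eta(1_A\gamma'1_A)+O(P)=\tr\eta(1_An1_A)+O(P).
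\]
The state $\om_2$ is obtained from $\rho'$ by an operation on $B$ alone. Monotonicity and the Araki--Lieb inequality give
\[
2\,\RS(\rho'_A)\ge\RI(\rho')\ge\RI(\om_2)\ge2\,\RS(\rho_A')-2\,\RS(\om_2).
\]
Thus
\[
\RI(\rho')=2\,\RS(\rho_A')+O(P)=2\tr\eta(1_An1_A)+O(P).
\]
We have used only that $\gamma'$ is a multiplier satisfying \eqref{energy:eq}. So the same formula holds for $\rho_0$, and the theorem follows in this case.

\subsection{The case $\alpha T>1$}
Here $\la=T$. Take $X=(\partial A)^{2/\la}$, with $v=1$ on $(\partial A)^{1/\la}$. Then $u1_A$ and $u1_B$ also have Lipschitz constants $O(\la)$.

\begin{lem}\label{trial:lem}
Let $\tilde\om=\rho_0$, and let $\om$ be either $\rho'$ or $\rho'_A\otimes\rho'_B$. Then $\RS(\om_1)\le\RS(\rho')+O(P)$.
\end{lem}

\begin{proof}
By the Gibbs variational principle it suffices to show that $\om_1(H')-\rho'(H')=O(\la P)$. The density matrix of $\om_1$ is $\sum_iu_i\gamma_iu_i$, with $\sum u_i^2=1$. The pairs $(u_i,\gamma_i)$ are $(u,\gamma'),(v,n)$ in the first case, and $(u1_A,\gamma'),(u1_B,\gamma'),(v,n)$ in the second.

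We check that $\om_1$ is $C\la$-cold. Let $f=b\delta_x$ be as in the first line of \eqref{cold:eq}. Replacing $u_i$ by its value at $x$ and using \eqref{energy:eq}, we get
\[
\|\gamma_i^{1/2}u_if\|\le\|\gamma_i^{1/2}f\|+C\la\,\bigl\||\cdot-x|f\bigr\|\lesssim D\la\mu^{-1/2}.
\]
The second line of \eqref{cold:eq} is checked in the same way, with $1-\gamma_i$. A ball disjoint from $X$ lies in $A$ or in $B$, so $\om_1$ and $\rho'$ coincide on it. By Theorem \ref{normal:thm}(2), $\om_1(R)-\rho'(R)=O(\la P)$.

For the quadratic part we use the localization identity
\[
\tr(e\,u_i\gamma_iu_i)=\|u_i\|^2\int e\gamma_i-\frac12\sum_{z,\sigma}\check e(z)\check\gamma_{i,\sigma}(-z)\,\|u_i(\cdot+z)-u_i\|^2 .
\]
Here $\|u_i(\cdot+z)-u_i\|^2\lesssim|z|^2\la P$. We claim that $\sum|z|^2|\check e(z)||\check\gamma_{i,\sigma}(-z)|\lesssim1$. The contribution of $h$ is bounded, since $\check h$ has finite support. For $\nu=e-h$ split $\gamma_i=n+(\gamma_i-n)$. The contribution is at most
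\[
\bigl\||z|^{3/2}\check\nu\bigr\|\,\bigl\||z|^{1/2}\check n\bigr\|+\bigl\||z|^2\check\nu\bigr\|\,\|\gamma_i-n\|_{L^2}\lesssim1,
\]
by Condition \ref{e:cond}, \eqref{half:eq} and \eqref{energy:eq}. Therefore
\[
\om_1(d\Gamma(e))-\rho'(d\Gamma(e))=\|v\|^2\int e\,(n-\gamma')+O(\la P)=O(\la P),
\]
as $\|v\|^2\lesssim P/\la$.
\end{proof}

\underline{Upper bound.} Take $\om=\rho'_A\otimes\rho'_B$. The density matrix of $\om_2$ has the same diagonal blocks as $\gamma_2$. By subadditivity, \eqref{gauss:eq}, \eqref{rot:eq} and \eqref{close:eq},
\[
\RS(\om_2)\le\tr\eta((\gamma_2)_\rd)\le\tr\eta(n_\rd)+O(P).
\]
Insert this bound and Lemma \ref{trial:lem} into \eqref{sub:eq}:
\[
\RS(\rho'_A)+\RS(\rho'_B)+\tr\eta(n)\le\RS(\rho')+\tr\eta(n_\rd)+O(P).
\]
In other words, $\RI(\rho')\le\RI(\rho_0)+O(P)$.

\underline{Lower bound.} Take $\om=\rho'$, so that $\om_2$ has density matrix $\gamma_2$. By \eqref{sub:eq}, Lemma \ref{trial:lem} and \eqref{close:eq},
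\[
\RS(\om_2)\ge\tr\eta(n)-O(P)\ge\tr\eta(\gamma_2)-O(P).
\]
Now \eqref{gauss:eq} shows that the entropies of $\om_2$ on $A$, on $B$ and on the whole torus are within $O(P)$ of their quasi-free values. Using \eqref{close:eq} once more, we get $\RI(\om_2)=\RI(\rho_0)+O(P)$.

Let $A_0$ and $B_0$ be the parts of $A$ and $B$ where $u\ne0$. The operators that define $\om_2$ on $A$ involve only $a_{x\sigma}$ with $x\in A$ and $\tilde a_{x\sigma}$ with $x\in A_0$, and similarly for $B$. By monotonicity, $\RI(\om_2)$ is at most $\RI(\rho')$ plus the mutual information of $A_0$ and $B_0$ in the state $\rho_0$. The latter is $O(P)$, by \eqref{rot:eq} and Lemma \ref{schatten:lem}(1). Hence $\RI(\rho')\ge\RI(\rho_0)-O(P)$.

This proves Theorem \ref{comp:thm}. Together with Theorem \ref{free:thm} it gives Theorem \ref{main:thm}. \qed

\end{document}
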